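\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fu}{\mathfrak u}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\DeclareMathOperator{\srk}{srk}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\st}{st}

\newtheorem*{main}{Main Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{defn}[thm]{Definition}
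\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On split planes and bounded cohomology below the splitting rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be a cocompact lattice acting on a symmetric space $X$ of non-compact type. Call a tangent plane split if it contains a non-zero vector commuting with the whole plane. We prove that a cohomology class of $\Gamma$, of any degree, is bounded if its harmonic representative vanishes on split planes, and we verify this condition for large families of Vogan--Zuckerman modules. The comparison map is surjective above the splitting rank $\srk(X)$. It is also surjective in explicit degrees at or below $\srk(X)$ for irreducible lattices in products and for lattices in $\Sp(p,q)$, $\SU^*(2m)$ and $\SO^*(4r+2)$, and in all degrees for certain lattices in $\SU(p,q)$. For several other families we show that the threshold $\srk(X)+1$ is optimal.
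\end{abstract}

\maketitle

\section{Introduction}

A real cohomology class of a group is \emph{bounded} if it is represented by a bounded cocycle, that is, if it lies in the image of the comparison map from bounded cohomology. For the fundamental group of a closed aspherical manifold, this map is surjective in degree $k$ exactly when every non-zero homology class of degree $k$ has positive $\ell^1$-norm \cite{Gr}.

Throughout, $X=G/K$ is a symmetric space of non-compact type, of dimension $n$ and rank $r$, where $G=\mathrm{Isom}^0(X)$. We write $\fg=\fk+\fp$ for the Cartan decomposition, and $\Gamma$ denotes a cocompact torsion-free lattice in $G$. There are two comparison maps,
$$\eta:H^*_{c,b}(G,\R)\to H^*_c(G,\R)\qquad\text{and}\qquad \eta':H^*_b(\Gamma,\R)\to H^*(\Gamma,\R).$$
Dupont \cite{Du} asked whether $\eta$ is always surjective. After partial results such as \cite{HO}, this was recently proved by Kupers, Rudenko and Sierra \cite{KRS}. Surjectivity of $\eta$ accounts for the \emph{invariant} classes of $\Gamma$, those represented by $G$-invariant forms. For the other classes the relevant number has been the splitting rank $\srk(X)$, the largest dimension of the parallel set of a geodesic. The following conjecture of Lafont is recorded in \cite{KK}.

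\begin{conj}\label{conj}
If $X$ is irreducible, then $\eta'$ is surjective in all degrees $*>\srk(X)$.
\end{conj}

The top degree was settled by Lafont and Schmidt \cite{LS}, using estimates of Connell and Farb \cite{CF}, and by Bucher-Karlsson \cite{Bu}. Apart from a few small spaces, Kim and Kim \cite{KK} treated codimension one, as well as degrees $\geq\srk(X)+2$ in rank two, and Lafont and Wang \cite{LW} treated degrees $\geq n-r+2$. Wang \cite{W} then proved that $\eta$ and $\eta'$ are surjective in degrees $\geq\srk(X)+2$, as long as no factor of $X$ is $\mathbb H^2$ or the symmetric space of $\SL(3,\R)$, $\Sp(2,\R)$, $G_2^2$ or $\SL(4,\R)$.

There are obstructions in lower degrees. For simple $G$, Monod \cite{Mo} showed that only invariant classes can be bounded in degrees $<2r$. Wang \cite{W2} found lattices in $\SL(m,\R)$ for which $\eta'$ is not surjective in degree $\srk(X)$. Moreover, the Jacobian bounds used in the papers above fail at the splitting rank \cite[Theorem 5.6]{LW}. Our purpose is to produce bounded classes in degrees $\leq\srk(X)$ nonetheless.

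A subspace $V\subset\fp$ is \emph{split} if $[H,V]=0$ for some non-zero $H\in V$. Each $x\in i\fk$ determines a Vogan--Zuckerman module $A_x$, and $H^*(\Gamma,\C)$ is the sum of the corresponding isotypic parts $H^*(\Gamma)_x$ (see Section \ref{sec:VZ}).

\begin{main}
Let $X=G/K$ be any symmetric space of non-compact type and $\Gamma<G$ a cocompact torsion-free lattice.
\begin{enumerate}
\item A class in $H^*(\Gamma,\R)$ is bounded if its harmonic representative vanishes on all split planes. This applies to all invariant classes and to all classes of degree $>\srk(X)$.
\item Let $X$ be irreducible. Suppose that the largest eigenvalue of $\ad x$ on $\fk_\C$ exceeds its largest eigenvalue on $\fp_\C$, or that $x$ satisfies the condition in Table 1. Then every class in $H^*(\Gamma)_x$, in every degree, is bounded.
\item The map $\eta'$ is also surjective in the following degrees.
\begin{enumerate}
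\item If $\Gamma$ is irreducible and the irreducible factors $X_i$ of $X$ have dimensions $n_i$ and ranks $r_i$: for $*>n-\min_i\big(n_i-\srk(X_i)+r-r_i\big)$.
\item If $\fg=\mathfrak{sp}(p,q)$ with $p\geq q\geq2$ and $p\geq3$: for $*=\srk(X)$ and for $*<\min(2p+2q-3,\,pq)$.
\item If $\fg=\mathfrak{su}^*(2m)$ with $m\geq 3$: for $*<\min(4m-7,\,m(m-1)/2)$.
\item If $\fg=\mathfrak{so}^*(2m)$ with $m\geq5$ odd: for $*<\min(2m-4,\,(m-1)^2/4)$.
\end{enumerate}
\end{enumerate}
\end{main}

\begin{remark}
Part (1) contains Conjecture \ref{conj}, and its proof also recovers the surjectivity of $\eta$ from \cite{KRS}. It therefore contains the theorem of \cite{W}, with no excluded factors. Since $\srk(X)=n-\min_i(n_i-\srk(X_i))$, the range in (3a) is strictly larger than $*>\srk(X)$ whenever $X$ is reducible. For $(\mathbb H^2)^r$ it is $*>r$, whereas $\srk(X)=2r-1$.
\end{remark}

In three infinite families, part (2) covers almost all of the cohomology.

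\begin{cor}\label{cor:ds}
Let $\fg$ be $\mathfrak{su}(p,q)$ with $p\neq q$, or $\mathfrak{sp}(p,q)$, or $\mathfrak{so}^*(4r+2)$.
\begin{enumerate}
\item All classes coming from the discrete series are bounded.
\item Along a tower of finite index normal subgroups $\Gamma_j<\Gamma$ with trivial intersection, the cokernel of $\eta'$ has dimension $o([\Gamma:\Gamma_j])$, while $b_{n/2}(\Gamma_j)$ grows linearly in $[\Gamma:\Gamma_j]$.
\item If all classes of $\Gamma$ outside degree $n/2$ are invariant, then $\eta'$ is surjective in every degree.
\end{enumerate}
\end{cor}

{\bf Example of $\SU(6,5)$:} Clozel \cite{Cl} showed that the hypothesis of Corollary \ref{cor:ds}(3) holds for the congruence lattices in $\SU(p,q)$ arising from division algebras of prime degree $p+q$ with an involution of the second kind. For $\SU(6,5)$ we have $n=60$ and $\srk(X)=41$, so \cite{W} applies in degrees $\geq43$. The non-invariant cohomology of these lattices lies entirely in degree $30$, out of reach of Conjecture \ref{conj}. By the corollary, all of it is bounded.

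\medskip

Two further results show that the Main Theorem is sharp in many cases. The first determines the image of $\eta'$ in all degrees.

\begin{thm}\label{thm:converse}
Suppose each irreducible factor of $X$ has rank one or is the symmetric space of $\SL(3,\R)$, $\Sp(2,\R)$ or $G_2^2$. Then a class of $\Gamma$ is bounded if and only if its harmonic representative vanishes on all split planes.
\end{thm}

\begin{thm}\label{thm:sharp}
Let $X$ be irreducible of rank $\geq2$ and associated with one of the groups
\begin{gather*}
\SL(m,\R),\quad \SL(m,\C),\quad \SU^*(2m),\quad \SO(m,\C),\quad \SO(p,q)\ (p+q\text{ even}),\\
\Sp(m,\R),\quad E_6^6,\quad E_6^{-26},\quad E_6(\C),\quad E_7^7,\quad E_7^{-25},\quad E_7(\C).
\end{gather*}
Then for some $\Gamma$ the map $\eta'$ is not surjective in degree $\srk(X)$.
\end{thm}

The case of $\SL(m,\R)$ is the result of \cite{W2}. Thus the threshold in Conjecture \ref{conj} is optimal for all these groups, while by (3b) it is not optimal for $\Sp(p,q)$. We do not determine the optimal threshold for the remaining groups, nor whether the converse of part (1) holds for general $X$.

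\begin{remark}
Like \cite{LS,LW,W}, we straighten simplices by minimizing convex functions. We do not bound their volume, however, but only the part of it that a form vanishing on split planes can detect. Our convex functions are norms in representations, so that the theory of Kempf and Ness \cite{KN} and the \L ojasiewicz inequality take the place of eigenvalue matching. Section 2 contains the linear algebra and Section 3 the straightening and the proofs of the results above. The case by case computations are in the Appendix.
\end{remark}

\section{Split planes}

In Section \ref{sec:inv} we show that invariant forms vanish on split planes. Section \ref{sec:VZ} does the same for many Vogan--Zuckerman modules, and Section \ref{sec:red} deals with products.

\subsection{Parallel sets and invariant forms}\label{sec:inv}
We give $\fp$ the Killing metric. For $H\in\fp$ put $\fp^H=\{v\in\fp:[H,v]=0\}$. There is an orthogonal decomposition $\fp=\fp^H\oplus[H,\fk]$. If $H\neq0$, then $\fp^H$ is tangent to the parallel set of the geodesic with direction $H$, so $\srk(X)=\max_{H\neq0}\dim\fp^H$.

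\begin{defn}
Let $S^k\subset\Lambda^k\fp$ be the span of the $k$-vectors $H\wedge v_1\wedge\dots\wedge v_{k-1}$ with $H\in\fp$ and $v_l\in\fp^H$. A $k$-form on $X$ \emph{vanishes on split planes} if it annihilates all $G$-translates of $S^k$.
\end{defn}

The space $S^k$ is $K$-invariant, and it is zero for $k>\srk(X)$.

\begin{lem}\label{lem:inv}
Every $G$-invariant form vanishes on split planes.
\end{lem}

\begin{proof}
Let $\omega\in(\Lambda^k\fp^*)^K$, let $v_1,\dots,v_{k-1}\in\fp^H$, and let $(e_a)$ be an orthonormal basis of $\fp$. Evaluate the invariance of $\omega$ under $[H,e_a]\in\fk$ on $(e_a,v_1,\dots,v_{k-1})$ and sum over $a$. With $T_l=-\ad v_l\ad H$, this gives
$$\omega\Big(\sum_a(\ad e_a)^2H,v_1,\dots,v_{k-1}\Big)+\sum_l\sum_a\omega(e_a,v_1,\dots,T_le_a,\dots,v_{k-1})=0,$$
where $T_le_a$ replaces $v_l$. The symmetric operators $\ad v_l$ and $\ad H$ commute, so $T_l$ is symmetric on $\fp$ and $\sum_ae_a\wedge T_le_a=0$. Hence the double sum vanishes. Finally $\sum_a(\ad e_a)^2H=H/2$, since its inner product with $H'\in\fp$ is the trace of $\ad H\ad H'$ on $\fp$.
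\end{proof}

\subsection{Cohomological representations}\label{sec:VZ}
Let $x\in i\fk$. Denote by $\fl$ the kernel of $\ad x$ on $\fg_\C$ and by $\fu$ the sum of its positive eigenspaces. Put $R(x)=\dim(\fu\cap\fp_\C)$. Choose a Cartan subalgebra of $\fk_\C$ containing $x$, and a positive system making $x$ dominant. Let $\mu$ be the sum of the weights of $\fu\cap\fp_\C$, and let $V_\mu$ be the $K$-module with highest weight $\mu$.

We use the following facts from \cite{BW,VZ}. By Matsushima's formula, $H^k(\Gamma,\C)$ is the sum of the spaces $H^k(\fg,K;\pi)$ over the irreducible summands $\pi$ of $L^2(\Gamma\backslash G)$. Each $\pi$ that contributes is the module $A_x$ attached to the parabolic subalgebra $\fl+\fu$ for some $x$. There are finitely many of these, and $A_0$ is trivial. The harmonic forms contributed by $A_x$ are the elements of
$$H^k(\fg,K;A_x)=\Hom_K(\Lambda^k\fp_\C,A_x)=\Hom_K(\Lambda^k\fp_\C,V_\mu),$$
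and the lowest degree in which this space is non-zero is $R(x)$. We say that these forms have \emph{type} $x$, and write $H^*(\Gamma)_x$ for their span.

\begin{defn}
The element $x$ is \emph{non-splitting} if, for every non-zero $H\in\fp$, we have $\fu\cap[H',\fk_\C]\neq0$ for all $H'$ in a dense subset of $\Ad(K)H$.
\end{defn}

\begin{lem}\label{lem:type}
If $x$ is non-splitting, then harmonic forms of type $x$ vanish on $\Lambda^*\fp^H$ for every $H\neq0$. In particular they vanish on split planes.
\end{lem}

\begin{proof}
Such a form factors through the orthogonal projection onto the $V_\mu$-isotypic part of $\Lambda^*\fp_\C$. This part is generated under $K$ by vectors of weight $\mu$. Now $\mu(x)$ is the largest eigenvalue of $x$ on $\Lambda^*\fp_\C$, and its eigenspace is
$$E=\Lambda^{R(x)}(\fu\cap\fp_\C)\wedge\Lambda^*(\fl\cap\fp_\C).$$
Since $K$ permutes the spaces $\fp^H$, it suffices to prove that $E\perp\Lambda^*\fp^H_\C$ for all $H\neq0$. By continuity along the orbit of $H$, we may assume that $\fu\cap[H,\fk_\C]$ contains some $z\neq0$. Every element of $E$ is divisible by $z$, and $z\perp\fp^H_\C$. The claim follows.
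\end{proof}

For the classical groups in Table 1, $V^+$ and $V^-$ are the standard modules of $\fk$. We list the eigenvalues of $x$ with multiplicity as $a_1\geq a_2\geq\cdots$ on $V^+$ and $b_1\geq b_2\geq\cdots$ on $V^-$.

\begin{thm}\label{thm:types}
Let $X$ be irreducible and $x\neq0$.
\begin{enumerate}
\item If the largest eigenvalue of $\ad x$ on $\fk_\C$ exceeds its largest eigenvalue on $\fp_\C$, then $x$ is non-splitting.
\item If $x$ satisfies the condition in Table 1, it is non-splitting. If it does not, then $R(x)$ is at least the number in the last column.
\end{enumerate}
\end{thm}

{\small
\renewcommand{\arraystretch}{1.4}
$$\begin{array}{|c|c|c|c|}\hline
\text{Group}&V^+,\ V^-&\text{Condition}&\text{Otherwise }R(x)\geq\\ \hline
\Sp(p,q)&\C^{2p},\ \C^{2q}&a_1\neq b_1&\min(2p+2q-3,\ pq)\\
\SU^*(2m)&\C^{2m}&a_1>a_2&\min(4m-7,\ m(m-1)/2)\\
\SO^*(2m),\ m\text{ odd}&\C^m&a_1+a_m\neq0&\min(2m-4,\ (m-1)^2/4)\\
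\SU(p,q),\ p\neq q&\C^p,\ \C^q&a_1\neq b_1\text{ and }a_p\neq b_q&\text{--}\\
\SO(p,q)&\C^p,\ \C^q&a_2>b_1\text{ or }b_2>a_1&\text{--}\\ \hline
\end{array}$$}

\centerline{\bf Table 1: Non-splitting types for classical groups}

\begin{proof}
We prove (1) here and (2) in the Appendix. Let $y\in\fk_\C$ be an eigenvector for the largest eigenvalue. The spectrum of $\ad x$ on $\fp_\C$ is symmetric about $0$, so the hypothesis gives $[\fp_\C,y]\subset\fu$. Hence $[H',y]\in\fu\cap[H',\fk_\C]$ for every $H'\in\fp$.

If $H\neq0$, then $\Ad(K)H$ spans $\fp$, on which $\fk$ acts faithfully. So the analytic function $g\mapsto[\Ad(g)H,y]$ on the connected group $K$ is not identically zero. It is therefore non-zero on a dense set.
\end{proof}

For $\Sp(p,q)$ the remaining types can also be handled in the critical degree. The proof is in the Appendix.

\begin{prop}\label{prop:sp}
Let $\fg=\mathfrak{sp}(p,q)$ with $p\geq q\geq2$ and $p\geq3$. Then every harmonic form of degree $\srk(X)$ on $\Gamma\backslash X$ vanishes on split planes.
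\end{prop}

\subsection{Reducible symmetric spaces}\label{sec:red}
Let $X=\prod X_i$ with $X_i=G_i/K_i$ irreducible. An irreducible unitary representation of $G$ is a tensor product $\pi=\bigotimes\pi_i$. By the K\"unneth formula, its harmonic forms are sums of products $\bigotimes\omega_i$ with $\omega_i\in H^{k_i}(\fg_i,K_i;\pi_i)$.

\begin{lem}\label{lem:prod}
If, for each $i$, either $\pi_i$ is trivial or $k_i>\srk(X_i)$, then $\bigotimes\omega_i$ vanishes on split planes.
\end{lem}

\begin{proof}
Write $H=\sum H_i$ with $H_i\in\fp_i$. Then $\fp^H=\bigoplus\fp_i^{H_i}$. So each generator of $S^k$ is a sum of tensors whose $i$-th factor, for some $i$, lies in $H_i\wedge\Lambda^*\fp_i^{H_i}$. The form $\omega_i$ annihilates this factor, by Lemma \ref{lem:inv} or for reasons of degree.
\end{proof}

\section{Application to bounded cohomology}

\subsection{The straightening}
The analytic part of the argument is the following estimate.

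\begin{thm}\label{thm:st}
There is a $G$-equivariant assignment of piecewise smooth simplices $\st(y_0,\dots,y_k)$ to tuples of points of $X$, compatible with faces and depending smoothly on the points, with the following property. For each $k\geq1$ there is a constant $C_k$ such that
$$\Big|\int_{\st(y_0,\dots,y_k)}\omega\,\Big|\leq C_k\sup_X|\omega|$$
for all $y_0,\dots,y_k$ and every $k$-form $\omega$ that vanishes on split planes.
\end{thm}

The proof has five steps. Fix a maximal abelian subspace $\fa\subset\fp$ and a positive system of restricted roots, and let $W$ be the Weyl group.

\medskip
\textbf{Step 1: Generic weights.} Call a subspace $\fa_0\subset\fa$ \emph{singular} if it is an intersection of root hyperplanes, allowing $\fa_0=\fa$. We choose irreducible finite dimensional real representations $(\rho_i,V_i)$ of $G$, for $i=0,1,2,\dots$, whose highest restricted weights $\lambda_i$ are strictly dominant and satisfy the following condition.
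\begin{itemize}
\item[(G)] For every singular $\fa_0$, every set $I$ of at most $\dim\fa_0$ indices and all $\tau_i\in W$, the restrictions $(\tau_i\lambda_i)|_{\fa_0}$, $i\in I$, are linearly independent.
\end{itemize}
This is possible by induction. Each new $\lambda_i$ has to avoid finitely many proper subspaces of $\fa^*$, and the highest restricted weights include all dominant elements of some lattice in $\fa^*$.

Give $V_i$ an inner product for which $\fk$ acts by skew-symmetric and $\fp$ by symmetric operators. Give $\End(V_i)$ the Hilbert--Schmidt norm, and let $G$ and $\fg$ act on it by left multiplication.

\medskip
\textbf{Step 2: The simplices.} Put $D_i(gK,hK)=\|\rho_i(g^{-1}h)\|^2$. This function is $G$-invariant, and it is proper in its first variable because $\lambda_i$ is strictly dominant. Its second derivative along $t\mapsto g\exp(tv)K$ at $t=0$ is $4\|v\,\rho_i(g^{-1}h)\|^2$, which is positive for $0\neq v\in\fp$. Hence, for $\mathbf z=(z_0,\dots,z_k)\in X^{k+1}$ and $s\in\Delta^k$, the function $\sum_is_iD_i(\cdot,z_i)$ has a unique minimum point $\sigma_{\mathbf z}(s)$. It depends smoothly on $(s,\mathbf z)$.

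Different vertices carry different weights here, so we subdivide to obtain compatibility with faces. Every point of $\Delta^k$ has the form $\sum s_i\beta_{F_i}$, where $F_0\subset\dots\subset F_k$ are faces with $\dim F_i=i$, and $\beta_F$ is the barycenter of $F$. Let $\st(y_0,\dots,y_k)$ send this point to $\sigma_{\mathbf z}(s)$, where $z_i=y_{\min F_i}$. The value involves only those $F_i$ with $s_i>0$. So the map is well defined, equivariant and compatible with faces. It consists of $(k+1)!$ pieces, and it remains to bound $\int_{\sigma_{\mathbf z}}\omega$ independently of $\mathbf z$.

\medskip
\textbf{Step 3: A compact model for the derivative.} Let $\mathcal E=\bigoplus_{i=0}^k\End(V_i)$. A vector $b\in\R^{k+1}$ acts on $w=(w_i)\in\mathcal E$ by $bw=(b_iw_i)$, and this commutes with the action of $G$. Define
$$Z=\big\{w\in\mathcal E:\ w_i\in\overline{\R_{>0}\,\rho_i(G)},\quad\|w\|=1,\quad\langle uw,w\rangle=0\text{ for all }u\in\fp\big\}.$$
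This set is compact, semialgebraic and $K$-invariant. The next lemma is the reason for condition (G).

\begin{lem}\label{lem:free}
If $w\in Z$, $v\in\fp$ and $vw=0$, then $v=0$.
\end{lem}

\begin{proof}
Suppose $v\neq0$. After conjugating by $K$ we may assume $v\in\fa$. Let $\fa_0$ be the smallest singular subspace containing $v$, and let $I=\{i:w_i\neq0\}$.

Fix $i\in I$. By the Cartan decomposition, $w_i$ is a limit of multiples of $\rho_i(g_j\exp(H_j)g_j')$ with $g_j,g_j'\in K$ and $H_j$ dominant. Pass to a subsequence along which $g_j\to g$, the $g_j'$ converge, and $\alpha(H_j)$ converges in $[0,\infty]$ for each simple root $\alpha$. Let $\Theta$ be the set of simple roots with finite limit. Then the image of $w_i$ is $\rho_i(g)U$, where $U$ is the sum of the weight spaces of $V_i$ whose weights lie in $\lambda_i+\mathrm{span}(\Theta)$.

Thus $v'=\Ad(g)^{-1}v$ annihilates $U$. Write $v'=v_0+\sum_{\alpha>0}(X_\alpha-\theta X_\alpha)$, where $v_0\in\fa$, $X_\alpha\in\fg_\alpha$, and $\theta$ is the Cartan involution. For a unit vector $e$ of weight $\lambda_i$ we have $X_\alpha e=0$, and hence
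$$\|(\theta X_\alpha)e\|^2=-\lambda_i([X_\alpha,\theta X_\alpha])=|X_\alpha|^2\langle\lambda_i,\alpha\rangle.$$
The vectors $e$ and $(\theta X_\alpha)e$ have distinct weights, and $\lambda_i$ is strictly dominant. So $v'e=0$ forces $v'\in\fa$ and $\lambda_i(v')=0$. The same formula shows that $\lambda_i-\alpha$ is a weight of $U$ for each $\alpha\in\Theta$. Therefore $\Theta$ vanishes on $v'$.

The space $\fa_0$ commutes with the centralizer of $v$. It therefore lies in every maximal abelian subspace of $\fp$ containing $v$, and in particular in $\Ad(g)\fa$. By \cite[Chapter VII, Proposition 2.2]{He}, $\Ad(g)^{-1}$ agrees on $\fa_0$ with $\tau_i^{-1}$ for some $\tau_i\in W$. Roots vanishing on $v'=\tau_i^{-1}v$ vanish on $\tau_i^{-1}\fa_0$. Hence each $u\in\fa_0$ acts on the image of $w_i$ by the scalar $(\tau_i\lambda_i)(u)$, and $(\tau_i\lambda_i)(v)=0$.

The functionals $(\tau_i\lambda_i)|_{\fa_0}$, $i\in I$, all vanish at $v$, so they do not span $\fa_0^*$. By (G) we get $|I|<\dim\fa_0$, and by (G) again they are linearly independent. But $w\in Z$ gives $\sum_{i\in I}\|w_i\|^2(\tau_i\lambda_i)|_{\fa_0}=0$, a contradiction.
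\end{proof}

By the lemma, for each $w\in Z$ there is a unique linear map $L_w:\R^{k+1}\to\fp$ such that
\begin{equation}\label{eq:L}
\langle uw,\ bw-(L_wb)w\rangle=0\qquad\text{for all }u\in\fp,\ b\in\R^{k+1}.
\end{equation}
It is continuous and semialgebraic in $w$, and it kills $\mathbf 1=(1,\dots,1)$. Let $\epsilon_0,\dots,\epsilon_k$ be the standard basis of $\R^{k+1}$, and put
$$N(w)=\mathrm{dist}\big(L_w\epsilon_1\wedge\dots\wedge L_w\epsilon_k,\ S^k\big).$$

Now fix $z_i=h_iK$. Parametrize the interior of $\Delta^k$ by $a\in\{0\}\times\R^k$, taking $s_i$ proportional to $e^{2a_i}$. If $\sigma_{\mathbf z}(a)=gK$, let $w(a)$ be the positive multiple of $(e^{a_i}\rho_i(g^{-1}h_i))_i$ of norm one. It is well defined up to $K$. The vanishing of the gradient at $gK$ says exactly that $w(a)\in Z$.

Write $w=w(a)$ and $\sigma_{\mathbf z}(a+tb)=g\exp(v(t))K$ with $v(t)\in\fp$. Then $w(a+tb)$ is proportional to $\exp(-v(t))e^{tb}w$. Differentiating the equation $\langle uw,w\rangle=0$ along this curve gives $v'(0)=L_wb$. Consequently, if $\omega$ vanishes on split planes,
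\begin{equation}\label{eq:N}
\Big|\int_{\sigma_{\mathbf z}}\omega\,\Big|\leq\sup_X|\omega|\int_{\R^k}N(w(a))\,da.
\end{equation}

\medskip
\textbf{Step 4: An integrable function.} The algebra of polynomials on $\mathcal E_\C$ invariant under the complexification $G_\C$ is finitely generated. Choose real generators $f_1,\dots,f_M$ of positive degree, each homogeneous in every variable $w_i$. Choose positive even powers $P_j$ of the $f_j$ having a common total degree $d$, and let $m_j\in\mathbb Z^{k+1}$ be the multidegree of $P_j$.

By the Kempf--Ness theorem \cite{KN}, the $G_\C$-orbit of a vector $w$ is closed if the norm, restricted to the orbit, is critical at $w$. This holds for $w\in Z$: in the directions of $\fp$ by definition, and in those of $i\fk$ because $w$ is real. Invariants separate closed orbits, so the $P_j$ have no common zero on $Z$. We can thus define continuous semialgebraic functions on $Z$ by
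$$p_j=\frac{P_j}{\sum_lP_l},\qquad J=\sum_B\prod_{j\in B}p_j,$$
where $B$ runs over the sets of $k+1$ indices for which $(m_j)_{j\in B}$ is a basis of $\R^{k+1}$.

\begin{lem}\label{lem:int}
For $0<\delta\leq1$, the integral $\int_{\R^k}J(w(a))^\delta\,da$ is bounded independently of $\mathbf z$.
\end{lem}

\begin{proof}
By invariance and homogeneity,
$$p_j(w(a))=\frac{c_je^{\langle m_j,a\rangle}}{\sum_lc_le^{\langle m_l,a\rangle}},$$
where the $c_j\geq0$ depend only on $\mathbf z$. It suffices to treat one set $B=\{j_0,\dots,j_k\}$ with all $c_{j_l}>0$. Put
$$t_l=\log(c_{j_l}/c_{j_0})+\langle m_{j_l}-m_{j_0},a\rangle,\qquad 1\leq l\leq k.$$
The vectors $m_{j_l}-m_{j_0}$ form a basis of $\mathbf 1^\perp$, so the affine map $a\mapsto t$ has non-zero integer determinant. Since $p_{j_l}/p_{j_0}=e^{t_l}$ and all $p_j\leq1$, we have $\prod_{j\in B}p_j\leq e^{-\max_l|t_l|}$. The contribution of $B$ is therefore at most $\int_{\R^k}e^{-\delta\max_l|t_l|}\,dt$.
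\end{proof}

\medskip
\textbf{Step 5: Comparing $N$ and $J$.}

\begin{lem}\label{lem:zero}
If $w\in Z$ and $J(w)=0$, then $N(w)=0$.
\end{lem}

\begin{proof}
The $m_j$ with $P_j(w)\neq0$ do not span $\R^{k+1}$. Let $b\neq0$ be orthogonal to them. It is not a multiple of $\mathbf 1$, since $\langle m_j,\mathbf 1\rangle=d$. All the $f_j$ are constant along the curve $e^{tb}w$, and the points of this curve have closed $G_\C$-orbits. So the curve lies in a single orbit, and $bw\in\fg_\C w$. Taking real parts gives $bw=\kappa w+vw$ with $\kappa\in\fk$ and $v\in\fp$. We have $\langle\kappa w,bw\rangle=0$ and $2\langle\kappa w,vw\rangle=\langle[v,\kappa]w,w\rangle=0$. Hence $\kappa w=0$, so that
$$bw=vw\qquad\text{and}\qquad L_wb=v.$$

If $v=0$, then $L_w$ kills both $b$ and $\mathbf 1$. Its rank is less than $k$, and $N(w)=0$.

Suppose $v\neq0$. Since $vw_i=b_iw_i$, the symmetric operator $v$ commutes with $w_iw_i^T$. For $u''=[v,\kappa']$ with $\kappa'\in\fk$, and for $u'\in\fp^v$, it follows that
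$$\langle u''w_i,w_i\rangle=\mathrm{tr}\,[v,\kappa'w_iw_i^T]=0,\qquad\langle u''w_i,u'w_i\rangle=\mathrm{tr}\,[v,u'\kappa'w_iw_i^T]=0.$$
Given $b'\in\R^{k+1}$, write $L_wb'=u'+u''$ according to $\fp=\fp^v\oplus[v,\fk]$, and take $u=u''$ in \eqref{eq:L}. We get $\|u''w\|^2=0$, so $u''=0$ by Lemma \ref{lem:free}. The image of $L_w$ thus lies in $\fp^v$ and contains $v$. It is a split plane, and $N(w)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:st}]
The functions $N$ and $J$ are continuous and semialgebraic on the compact semialgebraic set $Z$, and $J^{-1}(0)\subset N^{-1}(0)$. Under these conditions the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR} gives $N\leq CJ^\delta$ for some $C$ and some $0<\delta\leq1$. Combine this with \eqref{eq:N} and Lemma \ref{lem:int}.
\end{proof}

\subsection{Bounded classes}

\begin{proof}[Proof of the Main Theorem]
(1) Fix $o\in X$. By Theorem \ref{thm:st}, the assignment $(\gamma_0,\dots,\gamma_k)\mapsto\st(\gamma_0o,\dots,\gamma_ko)$ is an equivariant chain map from the homogeneous bar resolution of $\Gamma$ to the singular chains of $X$. So the class of a closed form $\omega$ on $\Gamma\backslash X$ is represented by the cocycle
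$$(\gamma_0,\dots,\gamma_k)\longmapsto\int_{\st(\gamma_0o,\dots,\gamma_ko)}\omega.$$
As $\Gamma\backslash X$ is compact, this cocycle is bounded when $\omega$ vanishes on split planes. That condition is empty for $k>\srk(X)$, and it holds for invariant forms by Lemma \ref{lem:inv}. For an invariant form the same formula defines a continuous bounded cocycle on $G$, which gives the surjectivity of $\eta$ by the van Est isomorphism.

(2) Apply Theorem \ref{thm:types}, Lemma \ref{lem:type} and part (1) to the real and imaginary parts of a harmonic form.

(3a) Let $\pi=\bigotimes\pi_i$ be a non-trivial summand of $L^2(\Gamma\backslash G)$. Since $\Gamma G_i$ is dense in $G$, every $\pi_i$ is non-trivial. By the vanishing theorem below the rank and Poincar\'e duality \cite[Chapters I and V]{BW}, $H^{k_j}(\fg_j,K_j;\pi_j)\neq0$ implies $k_j\leq n_j-r_j$. The hypothesis on the degree reads
$$\sum_jk_j>\srk(X_i)+\sum_{j\neq i}(n_j-r_j)\qquad\text{for every }i.$$
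So $k_i>\srk(X_i)$ for every $i$, and Lemma \ref{lem:prod} applies.

(3b)--(3d) A type $x$ contributes only in degrees $\geq R(x)$. In the stated low degrees, Theorem \ref{thm:types}(2) therefore leaves only invariant classes and non-splitting types. The degree $\srk(X)$ in (3b) is covered by Proposition \ref{prop:sp}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:ds}]
The module $A_x$ is in the discrete series exactly when $\fl\cap\fp_\C=0$, that is, when $R(x)=n/2$. In that case $0$ is not an eigenvalue of $\ad x$ on $\fp_\C$. For the three families, the conditions in Table 1 only ask that certain eigenvalues on $\fp_\C$ be non-zero. This proves (1).

By the limit multiplicity theorem of DeGeorge and Wallach \cite{DW}, each of the finitely many other $A_x$ has multiplicity $o([\Gamma:\Gamma_j])$. The Euler characteristic is non-zero and proportional to the index, and (2) follows. Under the hypothesis of (3), every non-trivial $A_x$ that occurs has $R(x)=n/2$, so (1) applies.
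\end{proof}

\subsection{Unbounded classes}

\begin{proof}[Proof of Theorem \ref{thm:converse}]
Each factor satisfies $\srk(X_i)=2r_i-1$; see \cite[Table 1]{W} for rank two. Let $\alpha$ be a bounded class of degree $k$. By induction of cocycles from $\Gamma$ to $G$, its component $\alpha_\pi\in H^k_c(G,\pi)$ is bounded for each irreducible summand $\pi$ of $L^2(\Gamma\backslash G)$.

Suppose $\pi_i$ is non-trivial, and write $G=G_i\times G'$ and $\pi=\pi_i\otimes\pi'$. Expand $\alpha_\pi=\sum_j\alpha_j\times\beta_j$, where $(\beta_j)$ is a homogeneous basis of $H^*_c(G',\pi')$ and $\alpha_j\in H^*_c(G_i,\pi_i)$.

Choose a cocompact torsion-free lattice $\Gamma'<G'$. By transfer, the $\beta_j$ remain independent in the reduced cohomology of $\Gamma'$. By the Hahn--Banach theorem there are finite cycles $\zeta_j$ of $\Gamma'$, with coefficients in the dual of $\pi'$, such that $\langle\beta_l,\zeta_j\rangle=\delta_{lj}$. The slant product of a bounded cocycle with a finite cycle is bounded, so each $\alpha_j=\alpha_\pi/\zeta_j$ is bounded.

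By Monod's theorem \cite{Mo}, the continuous bounded cohomology of $G_i$, with coefficients in a unitary representation without invariant vectors, vanishes in degrees $<2r_i$. Hence every non-zero $\alpha_j$ has degree $>\srk(X_i)$. This holds for each $i$ with $\pi_i$ non-trivial, so the harmonic representative of $\alpha$ vanishes on split planes by Lemma \ref{lem:prod}. The other implication is part (1) of the Main Theorem.
\end{proof}

For Theorem \ref{thm:sharp} we use geometric cycles, in the tradition of Millson and Raghunathan \cite{MR}. We need the following result of Rohlfs and Schwermer \cite[Theorem 4.11]{RS}. Let $\mathbf G$ be a connected anisotropic semisimple $\Q$-group with symmetric space $X$, and let $\sigma,\tau$ be commuting $\Q$-automorphisms of finite order. Suppose that:
\begin{itemize}
\item the fixed sets $X^\sigma$ and $X^\tau$ have complementary dimensions;
\item the group $\mathbf G^\sigma(\R)\cap\mathbf G^\tau(\R)$ is compact;
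\item the groups $\mathbf G(\R)$, $\mathbf G^\sigma(\R)$, $\mathbf G^\tau(\R)$ preserve the orientations of $X$, $X^\sigma$, $X^\tau$ respectively.
\end{itemize}
Then for a suitable torsion-free arithmetic subgroup, the cycles covered by $X^\sigma$ and $X^\tau$ have non-zero intersection number.

\begin{proof}[Proof of Theorem \ref{thm:sharp}]
In view of \cite{W2} we leave out $\SL(m,\R)$. It suffices to find a non-zero homology class of degree $\srk(X)$ represented by a manifold finitely covered by a product with $S^1$, since such a class has zero $\ell^1$-norm.

By \cite[Table 1]{W}, we have $\srk(X)=\dim\fp^H$ for some $H\in\fa$ such that $\ad H$ has eigenvalues $0,\pm1$, or $0,\pm1,\pm2$ in the case of $\Sp(m,\R)$. The involution $\sigma=\exp(\pi i\ad H)$ of $\fg$ commutes with $\theta$. There is a $\Q$-form of $\fg$ for which $\theta$, $\fa$ and the restricted root spaces are rational \cite{Ka}. Following Borel \cite{Bo}, put $F=\Q(\sqrt2)$ and consider the $F$-form $\fk_F+\sqrt[4]2\,\fp_F$. It is stable under $\sigma$ and $\theta$, and it is compact at the second real place of $F$. Let $\mathbf G$ be the restriction of scalars to $\Q$ of the corresponding simply connected group. Its arithmetic subgroups project to cocompact lattices in $G$.

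Suppose first that the eigenvalues are $0,\pm1$, and let $\tau=\sigma\theta$. Then $X^\sigma$ and $X^\tau$ are tangent to $\fp^H$ and $[H,\fk]$. Up to the compact factor at the second place, $\mathbf G^\sigma(\R)$ is the Levi subgroup $L$ of the maximal parabolic subgroup $P$ defined by $H$, and the common fixed group of $\sigma$ and $\tau$ is the compact group $L^\theta$. The latter is maximal compact in both fixed groups, and $\mathbf G(\R)$ is connected. So the orientation hypothesis holds if $L^\theta$ has positive determinant on $[H,\fk]$, or equivalently on the nilradical $\mathfrak n$ of $P$.

For the complex groups, $L$ is connected. For the others, $\det\Ad|_{\mathfrak n}$ is the $\iota$-th power of a real character of $L$, where $\iota$ is the Fano index of the complex flag variety $G_\C/P_\C$. It equals $2m$ for $\SU^*(2m)$, $p+q-2$ for $\SO(p,q)$, $12$ for $E_6$ and $18$ for $E_7$. These numbers are even, so the cycle covered by $X^\sigma$ is non-zero by \cite{RS}. The center and the derived group of $\mathbf G^\sigma$ are defined over $\Q$, so this cycle is finitely covered by a product with $S^1$.

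For $\Sp(m,\R)$ we have $X^\sigma=\mathbb H^2\times Y$, where $Y$ is the Siegel space of genus $m-1$, and both factors of $\mathbf G^\sigma$ are rational. Take $\Gamma$ neat and $\sigma$-stable. Then $B=\Gamma^\sigma\backslash X^\sigma$ is a complex submanifold of $\Gamma\backslash X$ which fibers over a closed hyperbolic surface $\Sigma$, and it is finitely covered by a product $\Sigma'\times B'$. Let $T\subset B$ be the preimage of a non-separating simple closed curve in $\Sigma$, and let $c\in H^1(\Sigma)$ be dual to the curve. Then $\dim T=\srk(X)$, and $T$ is finitely covered by $S^1\times B'$.

The Poincar\'e dual of $T$ in $\Gamma\backslash X$ restricts on $B$ to $\pm c\cup c_{m-1}(\nu)$, where $\nu$ is the normal bundle of $B$. Up to duality, $\nu$ is the tensor product of the Hodge bundles of the two factors. So on $\Sigma'\times B'$ this class is $\pm c$ times the top Chern class of the Hodge bundle of $B'$. That Chern class is non-zero, because the corresponding class on the compact dual, the Lagrangian Grassmannian, is non-zero. Hence $[T]\neq0$.
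\end{proof}

\section{Appendix}

We now prove Theorem \ref{thm:types}(2) and Proposition \ref{prop:sp}. Throughout, $x\neq0$.

\medskip
\emph{Case of $\Sp(p,q)$}: Here $\fk_\C=\Sym^2V^+\oplus\Sym^2V^-$ and $\fp_\C=V^+\otimes V^-$. The largest eigenvalues are $2\max(a_1,b_1)$ and $a_1+b_1$, so Theorem \ref{thm:types}(1) applies if $a_1\neq b_1$.

Otherwise $a_1=b_1>0$. Let $s\in[1,p]$ and $t\in[1,q]$ be the multiplicities of this eigenvalue in $V^+$ and $V^-$. Counting the positive eigenvalues on $\fp_\C$ that involve it gives
$$R(x)\geq s(2q-t)+t(2p-2s).$$
The right side is affine in each of $s$ and $t$. Its values at the four corners are $2p+2q-3$, $pq$, $2pq-p$ and $2pq-q$, which gives the bound in Table 1.

For Proposition \ref{prop:sp}, view $H\in\fp$ as a quaternionic $p\times q$ matrix. If it has rank $j$, then $\dim\fp^H\leq2j^2-j+4(p-j)(q-j)$, with equality for $j=1$. This expression is convex in $j$, and under our hypotheses it is smaller at $j=q$ than at $j=1$. So the splitting rank is attained only in rank one.

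Let $\fp_1$ and $\fp_2$ belong to the two factors of $\Sp(1,1)\times\Sp(p-1,q-1)$. Then $S^{\srk(X)}$ is generated under $K$ by $\fp_1\wedge\Lambda^{\mathrm{top}}\fp_2$. The group $\Sp(p-1)\times\Sp(q-1)$ acts trivially on this space, and $\Sp(1)\times\Sp(1)$ acts on its complexification as on $\C^2\otimes\C^2$.

By Lemmas \ref{lem:inv} and \ref{lem:type}, it suffices to show that $V_\mu$ does not occur in $S^{\srk(X)}\otimes\C$ when $a_1=b_1>0$. Write $\mu=(\mu_1,\dots,\mu_p;\mu'_1,\dots,\mu'_q)$ and $\varphi(a,b)=\sgn(a+b)+\sgn(a-b)$. Then
$$\mu_i=\sum_{j\leq q}\varphi(a_i,b_j),\qquad\mu'_j=\sum_{i\leq p}\varphi(b_j,a_i).$$
By the symplectic branching law \cite{Le}, the $\Sp(p-1)$-fixed vectors in the module of highest weight $(\mu_1,\dots,\mu_p)$ form either zero or an irreducible $\Sp(1)$-module of dimension $\mu_1-\mu_2+1$. If $V_\mu$ occurs, we therefore have $\mu_1-\mu_2=\mu'_1-\mu'_2=1$. In particular $a_2<a_1$ and $b_2<b_1$.

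In the sum $\mu_1-\mu_2=\sum_j\big(\varphi(a_1,b_j)-\varphi(a_2,b_j)\big)$ all terms are non-negative, and the first equals $1$. So $\varphi(a_2,b_2)=\varphi(a_1,b_2)=2$, which means $a_2>b_2$. The same argument for $\mu'$ gives $b_2>a_2$, a contradiction. This proves Proposition \ref{prop:sp}.

\medskip
\emph{Case of $\SU^*(2m)$}: Here $\fk_\C=\Sym^2V^+$, and $\fp_\C$ is the traceless part of $\Lambda^2V^+$. The largest eigenvalues are $2a_1$ and $a_1+a_2$, so Theorem \ref{thm:types}(1) applies if $a_1>a_2$. If $a_1$ has multiplicity $s\in[2,m]$, then $R(x)\geq\binom s2+2s(m-s)$. This is concave in $s$, with values $4m-7$ and $m(m-1)/2$ at the endpoints.

\medskip
\emph{Case of $\SO^*(2m)$, $m$ odd}: Here $\fk_\C=\End(V^+)$ and $\fp_\C=\Lambda^2V^+\oplus\Lambda^2(V^+)^*$. Replacing $x$ by $-x$ replaces $\fu$ by its complex conjugate, so we may treat the condition in the form $a_1+a_m>0$. If $e$ is an eigenvector for $a_1$, then $e\wedge V^+\subset\fu$.

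Let $H=A+\bar A\neq0$ with $A\in\Lambda^2V^+$, and let $U$ be the smallest subspace with $A\in\Lambda^2U$. Its dimension is even, so $0\neq U\neq V^+$. Elements of $\Hom(U,U^\perp)\subset\fk_\C$ annihilate $\bar A$, and their values on $A$ fill $U\wedge U^\perp$. So $U\wedge U^\perp\subset[H,\fk_\C]$. Write $e=e'+e''\in U\oplus U^\perp$. Then
$$e\wedge e'=e''\wedge e'\in\fu\cap[H,\fk_\C],$$
and this vector is non-zero for a dense set of $K$-conjugates of $H$.

If $a_1+a_m=0$, let $s,t\geq1$ be the multiplicities of $a_1$ and $a_m$, and put $u=s+t$. Then
$$R(x)\geq\binom s2+\binom t2+u(m-u)\geq\frac{u(u-2)}4+u(m-u).$$
The right side is concave on $[2,m]$, with endpoint values $2m-4$ and $((m-1)^2-1)/4$. As $R(x)$ is an integer, the bound in Table 1 follows.

\medskip
\emph{Case of $\SU(p,q)$, $p>q$}: Here $\fp_\C=\Hom(V^-,V^+)\oplus\Hom(V^+,V^-)$. If $a_1-b_1$ and $a_p-b_q$ have opposite signs, then both extreme eigenvalues of $x$ occur in the same one of $V^\pm$ and not in the other, so Theorem \ref{thm:types}(1) applies.

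Otherwise, replacing $x$ by $-x$ if needed, we have $a_1>b_1$ and $a_p>b_q$. Let $e\in V^+$ and $f\in V^-$ be eigenvectors for $a_1$ and $b_q$. Then $\fu$ contains $e\otimes(V^-)^*$ and $V^+\otimes f^*$.

Let $H=A+A^*\neq0$ with $A:V^-\to V^+$. Put $U^+=\mathrm{im}\,A$ and $U^-=(\ker A)^\perp$. Bracketing $H$ with $\Hom(U^+,(U^+)^\perp)$ and with $\Hom((U^-)^\perp,U^-)$ shows that $[H,\fk_\C]$ contains $\Hom(U^-,(U^+)^\perp)$ and $\Hom((U^-)^\perp,U^+)$. Write $e=e'+e''$ and $f=f'+f''$ according to $V^\pm=U^\pm\oplus(U^\pm)^\perp$. Then
$$e\otimes f'^*-e'\otimes f^*=e''\otimes f'^*-e'\otimes f''^*\in\fu\cap[H,\fk_\C].$$
This vector is non-zero when $e''\neq0$ and $f'\neq0$. Since $U^-\neq0$ and $\dim U^+\leq q<p$, that holds for a dense set of $K$-conjugates of $H$.

\medskip
\emph{Case of $\SO(p,q)$}: Here $\fk_\C=\Lambda^2V^+\oplus\Lambda^2V^-$ and $\fp_\C=V^+\otimes V^-$. If $a_2>b_1$, then $a_1+a_2>a_1+b_1$ and Theorem \ref{thm:types}(1) applies. The case $b_2>a_1$ is symmetric. This finishes the proof of Theorem \ref{thm:types}.

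\end{document}
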